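\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{\textbf{A}\hspace{-3pt}}

\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\De}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A control approach to heavy tails for the\\ stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, at every viscosity, the invariant measure of the two-dimensional stochastic Navier--Stokes equations violates the logarithmic Sobolev inequality for every power-law noise with finite enstrophy input. For smoother noise it violates the Poincar\'e inequality as well. The obstruction is that the $H^s$ norm of the vorticity, $s>1$, has stretched exponential tails. Its critical exponent of integrability lies between $4/(s+2)$ and $\min\{6/(s+2),\,4/(s+\frac12)\}$. The proof uses the stochastic control representation of exponential moments. Our controls act on five Fourier modes, so the tail estimates also apply to degenerate noise.
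\end{abstract}

\section{Introduction}

This note addresses the question whether the stationary state of a randomly forced planar fluid satisfies the functional inequalities of a Gaussian measure. On $\bbT^2=(\bbR/2\pi\bbZ)^2$ we consider the Navier--Stokes equations in vorticity form,
\begin{equation}\label{eq:SNS}
\De\omega+K\omega\cdot\nabla\omega\,\De t=\nu\Delta\omega\,\De t+Q\,\De W,\qquad K=(-\partial_2,\partial_1)\Delta^{-1},
\end{equation}
where $\nu>0$ and $W$ is a cylindrical Wiener process. For an invariant probability measure $\mu$, the Poincar\'e and logarithmic Sobolev inequalities attached to the generator of \eqref{eq:SNS} read
\begin{align}
\mathrm{Var}_\mu(\varphi)&\le C\int\|QD\varphi\|^2\,\De\mu,\tag{P}\label{eq:P}\\
\mathrm{Ent}_\mu(\varphi^2)&\le C\int\|QD\varphi\|^2\,\De\mu.\tag{LS}\label{eq:LS}
\end{align}
Here $\varphi$ ranges over smooth functions of finitely many Fourier coefficients which are bounded together with their derivatives, and $\|\cdot\|$ is the $L^2$ norm. These are the infinitesimal forms of exponential contraction of variance and entropy along the dynamics.

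There are several reasons to expect them. They hold when the nonlinearity is dropped, and for systems with a dissipative drift \cite{DDG02}. They hold for \eqref{eq:SNS} when the velocity is driven by space-time white noise, since the invariant measure is then Gaussian \cite{AC90,DD02}. For coloured noise the dynamics has a spectral gap in a Wasserstein distance \cite{HM08}. For power-law noise, Coe, Hairer and Tolomeo \cite{CHT25} have even shown that $\mu$ is equivalent to the Gaussian invariant measure of the linear equation. Kolmogorov operators and integration by parts for invariant measures of fluid equations were studied in \cite{BDD04,DD16}, but as far as we know the validity of \eqref{eq:P} and \eqref{eq:LS} for coloured noise has remained open.

Both inequalities force Lipschitz observables to have light tails, which links the problem to moment estimates. The $L^2$ norm of the vorticity has Gaussian tails under $\mu$. For higher Sobolev norms and for the dissipation scale, the available estimates are of polynomial or stretched exponential type, see \cite{BKL00,Mat02} and \cite[Chapter 2]{KS12}. These are upper bounds, and they do not tell whether the loss of Gaussian integrability is real. For the Burgers equation, heavy tails of the gradient were predicted by instanton calculus in \cite{BFKL97}.

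We prove that the loss is real, and deduce that \eqref{eq:LS} fails, as does \eqref{eq:P} for sufficiently smooth noise. To show that a moment is infinite, it suffices to find inexpensive controls that create small scales. We give two. The first builds a strong cellular flow and lets a hyperbolic stagnation point compress a weak perturbation, a mechanism familiar from gradient growth for the Euler equations \cite{Den09,Zla15}. The second stirs the fluid with the alternating shears of Pierrehumbert \cite{Pie94,BCG23}. Acting through short, strong pulses on low modes is an idea of Agrachev and Sarychev \cite{AS05}. In both cases the perturbation is kept small by the difference between enstrophy and energy, as in Marchioro's stability argument \cite{Mar86}.

Section~\ref{sec:main} states the results and reduces them to a control problem. Section~\ref{sec:shell} explains how to prescribe the large-scale flow. The bounds on Sobolev norms, and with them the main theorem, are proved in Section~\ref{sec:bounds}.

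\section{Tails of the invariant measure and their link with optimal control}\label{sec:main}

\subsection{Setting and main result}

We equip $\bbT^2$ with normalized Lebesgue measure. Vorticities have mean zero, and $\|f\|_{H^s}^2=\sum_{k\ne0}|k|^{2s}|\hat f(k)|^2$. The operator $Q$ is the Fourier multiplier with symbol $q_k=q_{-k}\ge0$.

\begin{assumption}\label{A1}
\begin{enumerate}[label=(\roman*)]
\item There are $r>1$ and $C<\infty$ such that $q_k\le C|k|^{-r}$ for all $k\neq 0$.
\item We have $q_k>0$ when $|k|=1$, and $q_{k_*}>0$ for some $k_*$ with $|k_*|\ge2$.
\end{enumerate}
\end{assumption}

One of our bounds needs a forced mode beyond a fixed wavenumber.

\begin{assumption}\label{A2}
One can take $|k_*|\ge N_0$, where $N_0$ is the absolute constant fixed in the proof of Proposition~\ref{prop:saddle}.
\end{assumption}

\begin{remark}
The power law $q_k\asymp|k|^{-r}$ satisfies both assumptions exactly when the enstrophy input $\sum q_k^2$ is finite. A noise acting on the modes $|k|\le N$ satisfies \textbf{A}\ref{A1} for every $r$ if $N\ge2$, and \textbf{A}\ref{A2} if $N$ is large enough, independently of $\nu$.
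\end{remark}

Fix $1<s<r$. We use the following standard facts, see \cite[Chapter 2]{KS12} for the solution theory. The Gaussian process
\[
z(t)=\int_0^te^{\nu(t-t')\Delta}Q\,\De W_{t'}
\]
has continuous paths in $H^s\cap C^1$, and its norm in $C([0,2];H^s\cap C^1)$ has Gaussian tails. Equation \eqref{eq:SNS} is solved pathwise for $\omega-z$, which for positive times is continuous in $H^s$ and locally square integrable in $H^{s+1}$. Invariant probability measures exist and are carried by $H^s$. For such a measure $\mu$ we set
\[
\alpha(s)=\sup\Big\{\alpha\ge0:\ \int\exp\big(\|\omega\|_{H^s}^{\alpha}\big)\,\mu(\De\omega)<\infty\Big\}.
\]

\begin{theorem}\label{thm:main}
Assume \textbf{A}\ref{A1}. Let $\nu>0$, let $\mu$ be any invariant probability measure of \eqref{eq:SNS}, and let $1<s<r$.
\begin{enumerate}[label=(\roman*)]
\item We have
\[
\frac4{s+2}\le\alpha(s)\le\frac6{s+2}.
\]
\item If \textbf{A}\ref{A2} holds too, then
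\[
\alpha(s)\le\frac4{s+\frac12}.
\]
\item Inequality \eqref{eq:LS} fails. Inequality \eqref{eq:P} fails if $r>4$, and under \textbf{A}\ref{A2} if $r>7/2$. They still fail when $\|QD\varphi\|$ is replaced by $\|D\varphi\|_{H^{-s}}$, provided in the case of \eqref{eq:P} that $s>4$, respectively $s>7/2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Since $\alpha(s)<2$, Fernique's theorem shows that $\mu$ is not the image of a Gaussian measure under a Lipschitz map into $H^s$. With H\"older's inequality, it also shows that $\mu$ has no density in $L^p$, $p>1$, with respect to a Gaussian measure on $H^s$. Under \textbf{A}\ref{A1}, the density found in \cite{CHT25} therefore has no finite moment of order larger than one.
\end{remark}

\begin{remark}
For smooth noise satisfying both assumptions, the theorem gives $\alpha(s)=4/s+O(s^{-2})$ as $s\to\infty$. It does not determine $\alpha(s)$ for fixed $s$. We also leave open \eqref{eq:P} for power laws with $1<r\le7/2$, and the weaker inequalities in which the gradient is measured in $H^{-s}$ with $s\le1$.
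\end{remark}

\subsection{Reduction to a control problem}

Let $\omega_0\sim\mu$ be independent of $W$. A \emph{control} is a process $h$ on $[0,2]$, progressively measurable for the filtration generated by $\omega_0$ and $W$, with values in the span of finitely many Fourier modes and with finite \emph{cost} $\frac12\bbE\int_0^2\|h\|^2\De t$. We denote by $\omega^h$ the solution of \eqref{eq:SNS} which starts at $\omega_0$ and is driven by $\De W+h\,\De t$. Thus $\omega=\omega^0$ is stationary.

For every measurable functional $G\ge0$ of the path and every control,
\begin{equation}\label{eq:BD}
\bbE\,G(\omega^h)\le\log\bbE\,e^{G(\omega)}+\frac12\,\bbE\int_0^2\|h\|^2\De t .
\end{equation}
This is the elementary half of the variational formula of \cite{BD98,BD00}: the relative entropy of the law of $(\omega_0,W+\int h)$ with respect to that of $(\omega_0,W)$ is at most the cost.

For an interval $I$ put $[\omega]_I=(|I|^{-1}\int_I\|\omega(t)\|_{H^s}^2\De t)^{1/2}$, and put $[\omega]_{\{t\}}=\|\omega(t)\|_{H^s}$.

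\begin{proposition}\label{prop:control}
Let $a,b>0$. Suppose that for all large $R$ there are a control of cost at most $R^{a+o(1)}$ and a deterministic interval $I\subset[0,2]$, possibly a point, such that $[\omega^h]_I\ge R^{b-o(1)}$ with probability at least $1/2$. Then $\alpha(s)\le a/b$.
\end{proposition}

\begin{proof}
Let $0<\alpha<\alpha'<\alpha(s)$. For large $x_0$, the function $\Psi(x)=\exp((x_0+x)^{\alpha/2})$ is convex on $\bbR_+$, and $\Psi(x)\le C\exp(x^{\alpha'/2})$. Jensen's inequality and stationarity give
\[
\bbE\exp([\omega]_I^\alpha)\le\int\Psi(\|\omega\|_{H^s}^2)\,\De\mu<\infty,
\]
uniformly in $I$. Then \eqref{eq:BD} yields $\frac12R^{\alpha b-o(1)}\le C+R^{a+o(1)}$, so $\alpha b\le a$.
\end{proof}

From now on, $C$ and $c$ denote positive deterministic constants which do not depend on $R$. The symbol $C_0$ is reserved for absolute constants, which in particular do not depend on $k_*$. All of them may change from line to line. Terms $o(\cdot)$ refer to $R\to\infty$ and are bounded deterministically.

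\section{Steering the first Fourier shell}\label{sec:shell}

In this section we prescribe a large-scale flow of amplitude $R$ while keeping the rest of the solution small.

Let $E$ be the span of $\cos x_j$ and $\sin x_j$, $j=1,2$. Let $\Pi$ be the orthogonal projection onto $E$, and write $\omega^\perp=\omega-\Pi\omega$. Set $M=1+\Delta^{-1}$ and $\cF(\omega)=\ip{M\omega}{\omega}$, which is the enstrophy minus the energy. For $\zeta\in E$,
\begin{equation}\label{eq:shell}
K\zeta\cdot\nabla\zeta=0,\qquad M\zeta=0,\qquad\ip{M\omega}{K\omega\cdot\nabla\omega}=0,\qquad\tfrac12\|\omega^\perp\|^2\le\cF(\omega)\le\|\omega^\perp\|^2 .
\end{equation}
The first identity and an integration by parts give
\begin{equation}\label{eq:reaction}
\|\Pi(K\omega\cdot\nabla\omega)\|\le C_0\|\omega\|\,\|\omega^\perp\| .
\end{equation}

We begin with a slow phase, which builds up a steady flow at quadratic cost.

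\begin{proposition}\label{prop:slow}
Assume \textbf{A}\ref{A1}, and let $\Omega\in E$ with $\|\Omega\|_\infty\le2$. For every $R\ge1$ there are a control on $[0,1]$ of cost at most $CR^2$ and an event $\cG$ with $\bbP(\cG)\ge1/2$, on which
\[
\sup_{[0,2]}\big(\|z\|_{H^s}+\|z\|_{C^1}\big)\le C,\qquad\|\omega^h(1)-R\Omega-z(1)\|_\infty\le CR^{3/8}.
\]
\end{proposition}

\begin{proof}
We drop the superscript $h$ and write $u=K\omega$. Since $Q$ is invertible on $E$, we may use the $E$-valued feedback control
\[
Qh=\Pi(u\cdot\nabla\omega)+R(1+\nu t)\Omega .
\]
Then $\Pi\omega(t)-Rt\Omega$ is an Ornstein--Uhlenbeck process which does not depend on $R$. By \eqref{eq:shell} and It\^o's formula, $\De\cF(\omega)\le C\,\De t+\De N_t$, where $N$ is a local martingale with $\De\langle N\rangle\le C\cF(\omega)\,\De t$. These bounds exclude blow-up, so the closed-loop equation is solved in the same way as \eqref{eq:SNS}. As $\|\omega_0\|$ has all moments, they also give
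\[
\bbE\sup_{t\le1}\|\omega(t)-Rt\Omega\|^4\le C .
\]
By \eqref{eq:reaction}, the cost is at most $CR^2$.

Let $v=\omega-Rt\Omega-z$. Let $\cG$ be the event on which $\sup_{[0,1]}\|v\|$ and the above norms of $z$ are at most a constant, chosen independently of $R$ so that $\bbP(\cG)\ge1/2$. We have
\[
\partial_tv+u\cdot\nabla v-\nu\Delta v=-Rt\,K(v+z)\cdot\nabla\Omega-u\cdot\nabla z+\Pi(u\cdot\nabla\omega).
\]
On $\cG$ the right-hand side is bounded by $CR$ in $L^8$, because $K$ maps $L^2$ into $L^8$. By Nash's estimate \cite{Nas58}, the propagator of the left-hand side over a time $t\le1$ maps $L^p$ into $L^\infty$ with norm at most $Ct^{-1/p}$, whatever the divergence-free drift. Duhamel's formula on $[1-t,1]$ gives
\[
\|v(1)\|_\infty\le Ct^{-1/2}+CRt^{7/8}.
\]
We conclude by taking $t=R^{-3/4}$.
\end{proof}

The slow phase is followed by a fast one, on the time scale $1/R$. Put
\[
\ell=\log R,\qquad\tau=1/\ell,\qquad\eps=\nu/R,\qquad\phi(x)=\sin(k_*\cdot x),
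\]
and fix deterministic parameters
\begin{equation}\label{eq:range}
R^{-1/2}\le\delta\le\ell^{-10},\qquad 0<T\le C\ell .
\end{equation}
The fast time $t\in[-\tau,T]$ corresponds to the original time $\mathsf t(t)=1+(t+\tau)/R$. Let $\zeta:[-\tau,T]\to E$ be adapted and Lipschitz, with $\|\zeta\|_\infty\le2$ and $\zeta=\Omega$ on $[-\tau,0]$. We continue the control of Proposition~\ref{prop:slow} by
\[
Qh(\mathsf t(t))=R^2\Big(\dot\zeta+\eps\zeta+\frac\delta\tau\mathbf 1_{\{t<0\}}\phi\Big),
\]
and by zero afterwards. The total cost is at most
\begin{equation}\label{eq:cost}
CR^2+CR^3\Big(\delta^2\ell+\bbE\int_0^T\|\dot\zeta\|^2\De t\Big).
\end{equation}
Define $\tilde z$, $\theta$, $u$ and $\cD$ by
\[
\tilde z(t)=\frac{z(\mathsf t(t))}R,\qquad\frac{\omega^h(\mathsf t(t))}R=\zeta+\theta+\tilde z,\qquad u=K(\zeta+\theta+\tilde z),\qquad\cD=\partial_t+u\cdot\nabla-\eps\Delta .
\]
By \eqref{eq:shell}, the perturbation $\theta$ solves
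\begin{equation}\label{eq:theta}
\cD\theta=-K\theta\cdot\nabla\zeta+f+\frac\delta\tau\mathbf 1_{\{t<0\}}\phi,\qquad f=-K\tilde z\cdot\nabla\zeta-u\cdot\nabla\tilde z .
\end{equation}
The next estimate says that $\theta$ grows only polynomially, however the first shell is driven.

\begin{proposition}\label{prop:fast}
On $\cG$ and for large $R$, we have $\|\theta(0)-\delta\phi\|_\infty=o(\delta)$. Moreover, for $0\le t\le T$,
\[
\|f\|_\infty\le C/R,\qquad\|\theta^\perp\|+\|\partial_t\Pi\theta\|\le C_0\delta,\qquad\|\theta(t)\|_\infty\le C_0\delta(1+t)^3 .
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:slow}, $\|\theta(-\tau)\|_\infty\le CR^{-5/8}=o(\delta)$. We argue up to the first time at which $\|\theta\|_\infty=\delta\ell^4$. Until then, $\|u\|_\infty\le C_0$ and $\|f\|_\infty\le C/R$.

On $[-\tau,0]$, the function $\rho=\theta-\delta(1+t/\tau)\phi$ satisfies $|\cD\rho|\le C(\|\rho\|_\infty+\delta)$. The maximum principle and Gr\"onwall's lemma give $\|\rho\|_\infty\le C(R^{-5/8}+\delta\tau)=o(\delta)$.

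For $t\ge0$ we test \eqref{eq:theta} against $M\theta=M(\zeta+\theta)$ and apply \eqref{eq:shell} to $\zeta+\theta$. Since $\ip{\theta}{K\tilde z\cdot\nabla\theta}=0$,
\[
\frac12\frac{\De}{\De t}\cF(\theta)\le-\ip{\Delta^{-1}\theta}{K\tilde z\cdot\nabla\theta}+\ip{M\theta}{f}\le\frac{C\delta\ell^4}R .
\]
By \eqref{eq:range}, the time integral of the right-hand side is $o(\delta^2)$. Hence $\|\theta^\perp\|\le C_0\delta$. Applying \eqref{eq:reaction} to $\zeta+\theta+\tilde z$ then gives $\|\partial_t\Pi\theta\|\le C_0\delta$, and therefore $\|\theta(t)\|\le C_0\delta(1+t)$.

Finally, $\|K\theta\|_\infty\le C_0\|\theta\|_{L^4}\le C_0\|\theta\|^{1/2}\|\theta\|_\infty^{1/2}$. By the maximum principle, $m(t)=\sup_{[0,t]}\|\theta\|_\infty$ obeys
\[
m(t)\le2\delta+C_0t\big(\delta(1+t)m(t)\big)^{1/2}.
\]
Thus $m(t)\le C_0\delta(1+t)^3$. For large $R$ this is less than $\delta\ell^4$ on $[0,T]$, so the estimates hold up to time $T$.
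\end{proof}

\section{Bounds on Sobolev norms}\label{sec:bounds}

We first treat the uncontrolled equation. Vorticity of size $\Lambda$ is smoothed by viscosity below the length scale $\Lambda^{-1/2}$, which suggests an $H^s$ norm of at most $\Lambda^{1+s/2}$.

\begin{proposition}\label{prop:upper}
Under \textbf{A}\ref{A1}, we have $\alpha(s)\ge4/(s+2)$.
\end{proposition}

\begin{proof}
Let $\omega$ be the stationary solution, let $p\ge6$ be even, and set $Y=\|\omega\|_{L^p}^p$. Mean-zero functions satisfy $\int\omega^{p-2}|\nabla\omega|^2\ge cY$, by Rellich's theorem applied to $|\omega|^{p/2}\operatorname{sgn}\omega$. Since $\sum q_k^2<\infty$, It\^o's formula for the $L^p$ norm \cite{Kry10} gives
\[
\De Y\le(-cY+CY^{1-2/p})\,\De t+\De N_t,\qquad\De\langle N\rangle\le CY^{2-2/p}\,\De t .
\]
By concavity, $Z=(1+Y)^{2/p}$ satisfies $\De Z\le(C-cZ)\,\De t+\De N'_t$ with $\De\langle N'\rangle\le CZ\,\De t$. For small $\lambda>0$ the drift of $e^{\lambda Z}$ is thus at most $C-e^{\lambda Z}$, whence $\int e^{\lambda Z}\De\mu<\infty$. The exponential martingale inequality shows that $\sup_{[0,1]}Z-Z_0$ has exponential tails. Consequently
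\[
\Lambda=1+\sup_{[0,1]}\big(\|\omega\|_{L^p}+\|z\|_{H^s}+\|z\|_{C^1}\big)
\quad\text{satisfies}\quad\bbE\,e^{c\Lambda^2}<\infty .
\]

The rest is pathwise. Write $u=K\omega$ and $v=\omega-z$, so that $\partial_tv-\nu\Delta v=-\operatorname{div}(u\omega)$ with $\|u\omega\|_{L^p}\le C\Lambda^2$. The operator $\nabla e^{\nu t\Delta}$ maps $L^p$ into $C^{1/2}$ with norm at most $Ct^{-3/4-1/p}$. Hence $\|v\|_{C^{1/2}}\le C\Lambda^2$ on $[\frac12,1]$. Splitting the Littlewood--Paley sum at frequency $J=\Lambda^2$, we get on this interval
\[
\|\nabla Kv\|_\infty\le C\big(J^{2/p}\|v\|_{L^p}+J^{-1/2}\|v\|_{C^{1/2}}\big)\le CG,\qquad G=\Lambda^{1+4/p}.
\]
Decompose $u\cdot\nabla\omega=Kv\cdot\nabla v+Kz\cdot\nabla v+\operatorname{div}(uz)$. We have
\begin{align*}
|\ip{Kv\cdot\nabla v}{v}_{H^s}|&\le C\|\nabla Kv\|_\infty\|v\|_{H^s}^2,\\
|\ip{Kz\cdot\nabla v}{v}_{H^s}|&\le C\|z\|_{H^s}\|v\|_{H^s}^2,\\
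\|uz\|_{H^s}&\le C\Lambda\,(\Lambda+\|v\|_{H^{s-1}}).
\end{align*}
The first line is the Kato--Ponce estimate \cite{KP88} for the velocity $Kv$ in $H^{s+1}$. The second follows from $\big||k|^s-|l|^s\big|\,|l|\le C(|k-l||l|^s+|k-l|^{s+1})$, since functions in $H^s$ have summable Fourier coefficients. The third holds because $H^s$ is an algebra. Therefore $y=\|v\|_{H^s}^2$ satisfies
\[
\dot y+\nu\|v\|_{H^{s+1}}^2\le CG\|v\|_{H^s}^2+C\Lambda^2\|v\|_{H^{s-1}}^2+C\Lambda^4\le\frac\nu2\|v\|_{H^{s+1}}^2+CG^{s+1}\Lambda^2,
\]
where we interpolated with $\|v\|\le C\Lambda$ and used $s>1$.

Interpolation also gives $\|v\|_{H^{s+1}}^2\ge c\Lambda^{-2/s}y^{1+1/s}$. So $\bar y=y/(\Lambda^2G^s)$ obeys $\dot{\bar y}\le G(C-c\bar y^{1+1/s})$ on $[\frac12,1]$. As $G\ge1$, this forces $\bar y(1)\le C$ regardless of $\bar y(\frac12)$. We have proved
\[
\|\omega(1)\|_{H^s}\le C\Lambda^{1+s/2+2s/p},
\]
and the claim follows by taking $p$ large.
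\end{proof}

We turn to the controls. The first one keeps the large-scale flow fixed during the fast phase, and so has almost quadratic cost.

\begin{proposition}\label{prop:saddle}
Assume \textbf{A}\ref{A1} and \textbf{A}\ref{A2}. For large $R$ there is a control of cost at most $CR^2\ell$ such that, at a deterministic time and with probability at least $1/2$,
\[
\|\omega^h\|_{H^s}\ge R^{s/2+1/4-o(1)}.
\]
\end{proposition}

\begin{proof}
We apply Section~\ref{sec:shell} with
\[
\zeta\equiv\Omega=\cos x_1-\cos x_2,\qquad\delta=R^{-1/2},\qquad e^T=R^{1/2}\ell^{-10},
\]
and work on $\cG$. The cost is bounded by \eqref{eq:cost}. The background velocity is $U=K\Omega=(\sin x_2,\sin x_1)$. In the coordinates $x=(\xi+\eta,\xi-\eta)$, the flow $X_t$ of $-U$ is given by
\begin{equation}\label{eq:flow}
\dot\xi=-\sin\xi\cos\eta,\qquad\dot\eta=\cos\xi\sin\eta .
\end{equation}
Since $\nabla U$ has operator norm at most $1$, we have $\|\nabla X_t\|_\infty\le e^t$ and $\|\nabla^2X_t\|_\infty\le Ce^{2t}$.

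With $k_*=(k_1,k_2)$, we have $\phi=\sin((k_1+k_2)\xi+(k_1-k_2)\eta)$. Changing the sign of $\Omega$ exchanges the roles of $\xi$ and $\eta$. We may thus assume $|k_1-k_2|\ge|k_*|$, and we put
\[
\eta_0=\frac{\pi}{2|k_1-k_2|}\le\frac\pi{2N_0}.
\]

\emph{Step 1: comparison with a passive scalar.} Let $\kappa=\ell^{-5}$ and $\chi=(|\nabla\Omega|^2+\kappa^2)^{1/2}$. By Proposition~\ref{prop:fast}, $\|K\theta(t)\|_\infty\le g(t):=C_0\delta(1+t)^3$. Define
\[
\Theta(t)=\delta\,\phi\circ X_t,\qquad B(t)=\int_0^tg(t')\,\chi\circ X_{t-t'}\,\De t'.
\]
Then $(\partial_t+U\cdot\nabla)\Theta=0$ and $(\partial_t+U\cdot\nabla)B=g\chi$. On $[0,T]$, the first spatial derivatives of $\Theta$ and $B$ are bounded by $C\delta e^T$, and the second ones by $C\delta\kappa^{-1}e^{2T}$. As $\|u-U\|_\infty\le C\delta\ell^3$,
\[
|\cD\Theta|+|\cD B-g\chi|\le C\delta\big(\delta\ell^3e^T+\eps\kappa^{-1}e^{2T}\big)\le C\delta\ell^{-7}.
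\]
Together with \eqref{eq:theta} and $|K\theta\cdot\nabla\Omega|\le g\chi$, this gives $\cD(\pm(\theta-\Theta)-B)\le C\delta\ell^{-7}$. By the maximum principle,
\begin{equation}\label{eq:barrier}
|\theta(T)-\Theta(T)|\le B(T)+o(\delta)\quad\text{on }\bbT^2 .
\end{equation}

\emph{Step 2: formation of a front.} Fix $|\xi_0|\le\kappa$ and start \eqref{eq:flow} at $(\xi_0,d)$, where $0<d\le\eta_0$. As long as $\eta\le\eta_0$, the quantity $|\xi|$ does not increase, and
\[
\frac{\De}{\De t}\log\tan\frac\eta2=\cos\xi\in[1-\kappa^2,1].
\]
The time at which $\eta$ reaches $\eta_0$ is continuous in $d$, vanishes for $d=\eta_0$, and diverges as $d\to0$. Choose $d$ so that it equals $T$. Since $\kappa^2T\le1$, we get $\eta(T-t')\le C_0\eta_0e^{-t'}$ for $0\le t'\le T$. In particular, $d\le Ce^{-T}$.

Let $P$ and $P'$ be the points with coordinates $(\xi_0,0)$ and $(\xi_0,d)$. The trajectory of $P$ stays in $\{\eta=0,\ |\xi|\le\kappa\}$. Therefore
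\[
\Theta(T,P)=o(\delta),\qquad|\Theta(T,P')|=\delta-o(\delta).
\]
Since $|\nabla\Omega|\le2(|\xi|+|\eta|)$, at both points we have
\[
B(T)\le C_0\int_0^Tg(t')\,(\kappa+\eta_0e^{-t'})\,\De t'\le C_0\delta\eta_0+o(\delta).
\]
We fix $N_0\geq 2$ so that $C_0\pi/(2N_0)\le1/8$, with $C_0$ the last constant in this display. Then \eqref{eq:barrier} gives
\begin{equation}\label{eq:front}
|\theta(T,P')-\theta(T,P)|\ge\delta/2 .
\end{equation}

\emph{Step 3: the Sobolev norm.} Consider the periodic functions $F_\xi(\eta)=\theta(T,\xi+\eta,\xi-\eta)$. A smooth frequency cutoff at $J\ge1$ and Bernstein's inequality give
\[
|F_\xi(d)-F_\xi(0)|\le CJd\,\|F_\xi\|_\infty+CJ^{1/2-s}\|F_\xi\|_{H^s(\bbT)} .
\]
For $J=e^T\ell^{-4}$ the first term on the right is $o(\delta)$, by Proposition~\ref{prop:fast}. So \eqref{eq:front} implies $\|F_\xi\|_{H^s(\bbT)}\ge c\delta J^{s-1/2}$ whenever $|\xi|\le\kappa$. By Parseval's identity,
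\[
\|\theta(T)\|_{H^s}^2\ge c\int_{-\pi}^{\pi}\|F_\xi\|_{H^s(\bbT)}^2\,\De\xi\ge c\kappa\delta^2J^{2s-1}.
\]
The contribution $\|\Pi\theta(T)\|\le C\delta\ell$ is negligible. Hence
\[
\|\omega^h(\mathsf t(T))\|_{H^s}\ge R\|\theta^\perp(T)\|_{H^s}-C\ge R^{1/2+(s-1/2)/2-o(1)}.\qedhere
\]
\end{proof}

This front occupies a small area, and it contradicts Gaussian tails only for $s>3/2$. To reach every $s>1$ we use a time-dependent flow. It is more expensive, but it carries a much larger perturbation to the viscous scale.

\begin{proposition}\label{prop:shears}
Assume \textbf{A}\ref{A1} and let $0<\beta<\min\{\frac12,s-1\}$. For large $R$ there are a control of cost at most $CR^3\ell$ and a deterministic interval $I$ such that, with probability at least $1/2$,
\[
[\omega^h]_I\ge R^{1+s/(2+2\beta)-o(1)}.
\]
\end{proposition}

\begin{proof}
Call \emph{shear} any vector field $V=(\sin(x_2+a),0)$ or $V=(0,\sin(x_1+a))$ with $a\in\pi\mathbb Q$, and put $S^V_\lambda(x)=x-\lambda V(x)$. In this proof, $C_\beta$ denotes constants depending only on $\beta$. Let $\sigma$ and $c_\beta$ be given by Lemma~\ref{lem:shears}. Fix a smooth function $\gamma$ on $[0,1]$ with $\gamma(0)=0$, $\gamma(1)=1$, $0\le\dot\gamma\le2$ and $\dot\gamma(0)=\dot\gamma(1)=0$.

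We apply Section~\ref{sec:shell} with $\Omega=0$, $\delta=\ell^{-10}$ and
\[
K\zeta(t)=\sigma\dot\gamma(t-n)V_n\quad\text{on }[n,n+1],\qquad T=n_0+\Big\lceil\frac{2\ell}{\log(1+c_\beta)}\Big\rceil .
\]
The shears $V_n$ and the integer $n_0$, which does not depend on $R$, are chosen below. The cost is bounded by \eqref{eq:cost}. We claim that on $\cG$, for large $R$,
\begin{equation}\label{eq:dissip}
\eps\int_0^T\|\theta\|_{H^{1+\beta}}^2\,\De t>\delta^2 .
\end{equation}

\emph{Step 1: leaving the low modes.} One coordinate of $k_*$ has modulus at least $2$, say the first. For $n<n_0$ take $V_n=(\cos x_2,0)$. For $\zeta\in E$ we have the identity
\[
K\zeta\cdot\nabla\theta+K\theta\cdot\nabla\zeta=K\zeta\cdot\nabla M\theta .
\]
So the linearized inviscid equation has the smooth solution $\phi_t=e^{\sigma(n+\gamma(t-n))L}\phi$ on $[n,n+1]$, where $L=-\cos x_2\,\partial_1M$. By Proposition~\ref{prop:fast}, the difference $\rho=\theta-\delta\phi_t$ satisfies $\|\rho(0)\|_\infty=o(\delta)$ and $|\cD\rho|\le C\|\rho\|_\infty+o(\delta)$ on $[0,n_0]$. Hence
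\begin{equation}\label{eq:linear}
\|\theta(n_0)-\delta e^{\sigma n_0L}\phi\|_\infty=o(\delta).
\end{equation}
Lemma~\ref{lem:shears}(i) and Proposition~\ref{prop:fast} now give
\begin{equation}\label{eq:L2}
\|\theta(t)\|\le C_0\delta(1+t-n_0),\qquad n_0\le t\le T .
\end{equation}

\emph{Step 2: the effect of one pulse.} For $n\ge n_0$, let $V_n$ be the first shear, in a fixed enumeration, which satisfies Lemma~\ref{lem:shears}(ii) for $\theta(n)$. This choice is adapted. On $[n,n+1]$ set
\[
S=S^{V_n}_{\sigma(1-\gamma(t-n))},\qquad\vartheta(t)=\theta(t)\circ S .
\]
Then $\vartheta(n)=\theta(n)\circ S^{V_n}_\sigma$ and $\vartheta(n+1)=\theta(n+1)$. With $w=K(\theta+\tilde z)$, equation \eqref{eq:theta} becomes
\[
\partial_t\vartheta+\tilde w\cdot\nabla\vartheta=(\eps\Delta\theta-K\theta\cdot\nabla\zeta+f)\circ S,\qquad\tilde w=(\nabla S)^{-1}\,w\circ S .
\]
The field $\tilde w$ is divergence-free, and $\|\nabla\tilde w\|_\infty\le C_0\|w\|_{C^1}$. Up to a constant factor, $\|\vartheta\|_{H^\beta}^2$ equals $\int_{\bbT^2}\int_{\bbR^2}|x-y|^{-2-2\beta}(\vartheta(x)-\vartheta(y))^2\,\De y\,\De x$. Changing variables along the flow of $\tilde w$ in this integral shows that
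\[
|\ip{\tilde w\cdot\nabla\vartheta}{\vartheta}_{H^\beta}|\le C_\beta\|w\|_{C^1}\|\vartheta\|_{H^\beta}^2 .
\]
Composition with $S^{\pm1}$ is uniformly bounded on each Sobolev space. In the $H^\beta$ scalar product with $\vartheta$, we place $\Delta\theta$ in $H^{\beta-1}$, the term $K\theta\cdot\nabla\zeta$ in $H^{2\beta}$, and $f$ in $L^2$. Since $2\beta<1$, we obtain
\begin{equation}\label{eq:energy}
\frac{\De}{\De t}\|\vartheta\|_{H^\beta}^2\ge-C_\beta\Big(\|w\|_{C^1}\|\vartheta\|_{H^\beta}^2+\eps\|\theta\|_{H^{1+\beta}}^2+\|\theta\|^2+\eps^{-1}\|f\|^2\Big).
\end{equation}

\emph{Step 3: iteration.} Suppose that \eqref{eq:dissip} fails. Splitting the Littlewood--Paley sum at frequency $R^{1/\beta}$ gives
\[
\|w\|_{C^1}\le C\ell\|\theta\|_\infty+CR^{-1}\big(1+\|\theta\|_{H^{1+\beta}}\big),
\]
so that $\int_0^T\|w\|_{C^1}\De t=o(1)$. Also $\eps^{-1}\|f\|^2\le C/R=o(\delta^2)$.

Put $y_j=\delta^{-2}\|\theta(n_0+j)\|_{H^\beta}^2$. For $n=n_0+j<T$, the choice of $V_n$ together with \eqref{eq:L2} and \eqref{eq:energy} yields, for large $R$,
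\begin{equation}\label{eq:recursion}
\delta^{-2}\|\vartheta(t)\|_{H^\beta}^2\ge(1+c_\beta)y_j-C_\beta(1+j)^2,\qquad t\in[n,n+1].
\end{equation}
At $t=n+1$ the left-hand side is $y_{j+1}$. The number $D=C_\beta\sum_{j\ge0}(1+j)^2(1+c_\beta)^{-j-1}$ does not depend on $n_0$. By Lemma~\ref{lem:shears}(i), \eqref{eq:linear} and lower semicontinuity of the $H^\beta$ norm, we can fix $n_0$ so that $y_0\ge D+1$ for all large $R$.

By induction, the right-hand side of \eqref{eq:recursion} is then at least $(1+c_\beta)^{j+1}$. On $[T-1,T]$ this gives
\[
\|\theta\|_{H^{1+\beta}}^2\ge c\|\vartheta\|_{H^\beta}^2\ge c\delta^2R^2,
\]
which contradicts the failure of \eqref{eq:dissip}. The claim is proved.

To conclude, note that $\|\theta\|\le1$ implies $\|\theta\|_{H^{1+\beta}}\le\|\theta\|_{H^s}^{(1+\beta)/s}$. By \eqref{eq:dissip} and Jensen's inequality,
\[
\frac1T\int_0^T\|\theta\|_{H^s}^2\,\De t\ge R^{s/(1+\beta)-o(1)}.
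\]
Since $\zeta$ and $\tilde z$ are bounded in $H^s$, the statement follows with $I=[\mathsf t(0),\mathsf t(T)]$.
\end{proof}

It remains to assemble these estimates.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\leavevmode
\begin{itemize}
\item \underline{Proof of (i).} The lower bound is Proposition~\ref{prop:upper}. Propositions~\ref{prop:control} and~\ref{prop:shears} give $\alpha(s)\le3/(1+\frac s{2+2\beta})$, and we let $\beta\to0$.

\item \underline{Proof of (ii).} By Proposition~\ref{prop:saddle}, we may apply Proposition~\ref{prop:control} with $a=2$ and $b=s/2+1/4$.

\item \underline{Proof of (iii).} Since $\|QD\varphi\|\le C\|D\varphi\|_{H^{-s}}$ for every $s<r$, it suffices to disprove the inequalities with the $H^{-s}$ norm. Let $F_n(\omega)$ be the $H^s$ norm of the projection of $\omega$ onto the modes $|k|\le n$. This function is $1$-Lipschitz on $H^s$, and its mean $m_n$ is bounded in $n$ by (i).

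A Poincar\'e inequality implies $\int e^{c(F_n-m_n)}\De\mu\le3$, and a logarithmic Sobolev inequality implies $\int e^{c(F_n-m_n)^2}\De\mu\le3$. In both cases $c>0$ depends only on the constant in the inequality \cite[Sections 4.4 and 5.4]{BGL14}. Letting $n\to\infty$, we get $\alpha(s)\ge1$ in the first case and $\alpha(s)\ge2$ in the second.

By (i), $\alpha(s)<2$ for all $s>1$, and $\alpha(s)<1$ for $s>4$. Under \textbf{A}\ref{A2}, part (ii) gives $\alpha(s)<1$ for $s>7/2$.\qedhere
\end{itemize}
\end{proof}

\appendix
\section{Computations for shear flows}

This appendix contains the two linear estimates used for Proposition~\ref{prop:shears}.

\begin{lemma}\label{lem:shears}
Let $0<\beta<\frac12$. There are $\sigma\in(0,\frac12]$ and $c_\beta,C_\beta>0$, depending only on $\beta$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Let $L=-\cos x_2\,\partial_1M$ and $\phi=\sin(k_1x_1+k_2x_2)$ with $|k_1|\ge2$. Then $\|e^{tL}\phi\|\le2\|\phi\|$ for all $t$, and $\sup_{n\in\mathbb N}\|e^{\sigma nL}\phi\|_{H^\beta}=\infty$.
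\item For every $\theta\in H^\beta$ there is a shear $V$ such that
\[
\|\theta\circ S^V_\sigma\|_{H^\beta}^2\ge(1+2c_\beta)\|\theta\|_{H^\beta}^2-C_\beta\|\theta\|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds for every $\sigma>0$. On functions of the form $e^{ik_1x_1}g(x_2)$, the operator $M$ has symbol $m_l=1-(k_1^2+l^2)^{-1}\in[\frac34,1)$. Moreover
\[
M^{1/2}LM^{-1/2}=-ik_1A,\qquad A=M^{1/2}\cos x_2\,M^{1/2}.
\]
Since $A$ is self-adjoint, the $L^2$ bound follows.

In Fourier variables, $A$ is the Jacobi matrix with zero diagonal and off-diagonal entries $\frac12\sqrt{m_lm_{l+1}}$. We check that it has no eigenvalue. As $\|Ag\|<\|g\|$ for $g\ne0$, an eigenvalue would lie in $(-1,1)$. Because $\sum_l(1-m_l)<\infty$, the transfer matrices of the eigenvalue equation are then invertible, summable perturbations of a fixed matrix conjugate to a rotation. No nonzero solution can therefore decay at infinity.

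The spectrum of $A$ is thus continuous. By Wiener's theorem, the orbit $(e^{tL}\phi)_{t\ge0}$ is not precompact in $L^2$. Neither is $(e^{\sigma nL}\phi)_{n\in\mathbb N}$, so this sequence is unbounded in $H^\beta$.

For (ii), let $V=(\sin(x_2+a),0)$ and $\psi(p)=|p|^{2\beta}$. Denote by $j_m(\lambda)$ the Fourier coefficients of $y\mapsto e^{-i\lambda\sin y}$. Averaging over the phase removes the off-diagonal terms:
\[
\frac1{2\pi}\int_0^{2\pi}\|\theta\circ S_\sigma^V\|_{H^\beta}^2\,\De a=\sum_{p\ne0}|\hat\theta(p)|^2\sum_{m\in\bbZ}|j_m(\sigma p_1)|^2\,\psi(p_1,p_2+m).
\]
The weights $|j_m(\lambda)|^2$ form a symmetric probability distribution. By Parseval's identity, its second and fourth moments are $\frac12\lambda^2$ and $\frac38\lambda^4+\frac12\lambda^2$.

For every $m$, the value $\psi(p_1,p_2+m)$ is at least its third-order Taylor polynomial in $m$ minus $C_\beta|p|^{2\beta-4}m^4$. For $|m|\le|p|/2$ this is Taylor's theorem, and otherwise it follows from $\psi\ge0$. The inner sum is therefore at least
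\[
\psi(p)+\frac{\sigma^2}4p_1^2\,\partial_2^2\psi(p)-C_\beta\sigma^4\psi(p)-C_\beta .
\]
The same holds for vertical shears, with the indices exchanged. Furthermore,
\[
p_1^2\partial_2^2\psi+p_2^2\partial_1^2\psi=2\beta\psi\Big(1-4(1-\beta)\frac{p_1^2p_2^2}{|p|^4}\Big)\ge2\beta^2\psi .
\]
So the average of $\|\theta\circ S^V_\sigma\|_{H^\beta}^2$ over the phase and the two directions is at least
\[
\Big(1+\frac{\beta^2\sigma^2}4-C_\beta\sigma^4\Big)\|\theta\|_{H^\beta}^2-C_\beta\|\theta\|^2 .
\]
We choose $\sigma$ so small that the bracket exceeds $1$, and call it $1+2c_\beta$. Some direction and phase do at least as well as the average. By continuity in $a$, the phase can be taken in $\pi\mathbb Q$ after increasing $C_\beta$.
\end{proof}

\end{document}
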